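\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\defn}[1]{\textit{\textbf{\boldmath #1}}}
\renewcommand{\paragraph}[1]{\vspace{0.09in}\noindent{\bf\boldmath #1.}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Minimum Spanning Forests in Time $m^{1+\epsilon}$\\ using Polylogarithmic Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that outputs the exact minimum spanning forest of a read-only graph with $m$ edges in time $O(m^{1+\epsilon})$, using only $(\log m)^{O(1/\epsilon)}$ bits of working memory. Here $\epsilon\in(0,1)$ is any constant, the weights are integers of $O(\log m)$ bits, and the adjacency arrays are either sorted or cross-linked. With $2^{O((\log\log m)^2)}$ bits of memory, the running time drops to $m^{1+o(1)}$. To our knowledge, the algorithms in the literature that achieve comparable speed use at least one bit per vertex, and those that use polylogarithmic memory take at least quadratic time on sparse graphs.

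We also give a second algorithm, which accesses the weights only through comparisons. It has the same polylogarithmic memory bound and runs in time $O(m^{4/3+\epsilon})$.
\end{abstract}

\section{Introduction}

A \defn{minimum spanning forest} of a weighted undirected graph consists of a spanning tree of least total weight for each connected component. Computing one is a basic step in network design, in single-linkage clustering, and in finding bottleneck paths.

An algorithm for a read-only input can be judged by its \defn{time} and by its \defn{space}, the number of bits of working memory that it uses. Each resource is well understood on its own. On a graph with $n$ vertices and $m$ edges, the minimum spanning forest can be found in linear expected time \cite{KKT}. It can also be found in space $O(\log n)$. Indeed, an edge belongs to the forest exactly when no path of lighter edges joins its endpoints, so one connectivity test per edge suffices \cite{NT}, and connectivity can be decided in logarithmic space \cite{AKLLR,Reingold}. We call this the \defn{Edge-by-Edge Algorithm}.

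Saving both resources at once has been much harder. Space-efficient versions of Prim's algorithm run in nearly linear time with $O(n)$ bits \cite{EHK}, and even with $n+o(n)$ bits \cite{BCRS}, but they must remember which vertices have been reached. Kruskal's algorithm begins by sorting, which takes nearly quadratic time in polylogarithmic space \cite{Beame}. Time $O(mn)$ is possible in logarithmic space if the algorithm may rotate the adjacency lists of its input \cite{CMRS}. For Euclidean instances in the plane there are algorithms that walk around the faces of a planar graph \cite{AMRW,BBM}. For general read-only graphs and polylogarithmic space, the best bound that we know of is the $\tilde O(mn^2)$ time of the Edge-by-Edge Algorithm.

There are two obstacles to doing better. First, a single connectivity test is already slow. A sequence of time-space tradeoffs \cite{BKRU,BF,Feige} led to Kosowski's bound of $\tilde O(\max\{n^2/S,m\})$ time in space $S$ \cite{Kosowski}. He left its optimality open, and a significant improvement has been regarded as unlikely \cite{AJPW}.\footnote{Edmonds \cite{Edmonds} showed that a probabilistic jumping automaton needs either space $\Omega(\log^2 n/\log\log n)$ or time $n^{1+\Omega(1/\log\log n)}$. This is consistent with our bounds.} Second, even a linear-time test would leave the Edge-by-Edge Algorithm quadratic, and there is no room to remember what earlier tests have learned.

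\paragraph{Results}
We show that the whole forest can be computed in little more than the time needed to read the graph. For integer weights of $O(\log m)$ bits, our \defn{Elder Algorithm} runs in time $O(m^{1+\epsilon})$ and space $(\log m)^{O(1/\epsilon)}$, and it is correct with high probability. A different parameter setting gives time $m^{1+o(1)}$ and space $2^{O((\log\log m)^2)}$. If weights can only be compared, then a variant runs in time $O(m^{4/3+\epsilon})$ and space $(\log m)^{O(1/\epsilon)}$. We access the graph in the same way as Kosowski's algorithm does.

The algorithm gives each vertex a random age. It asks each vertex for the smallest weight threshold at which that vertex becomes connected to an older one. The answers are exactly the edges of the forest, and for most vertices the answer is determined by a small component. To exploit this, we develop a subroutine called the \defn{Escape Test}, which can search a component of at most $K$ vertices in time $K^{1+\epsilon}(\log m)^{O(1/\epsilon)}$ and polylogarithmic space. With $K=\Theta(m)$, the subroutine decides connectivity, so it also overcomes the first obstacle.

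Several ingredients come from earlier work. The assignment of forest edges to vertices is the elder rule of persistent homology \cite{EH}. Searches with heavy-tailed random budgets were used by Chazelle, Rubinfeld, and Trevisan \cite{CRT} to estimate the weight of the forest. The Escape Test joins sampled vertices by short walks, as in \cite{BKRU,DGGP}, and it recurses on implicitly represented graphs, as in \cite{Reingold}. Its shortcuts adapt the sampling hierarchy of Thorup and Zwick \cite{TZ}, which is known to yield paths with few edges \cite{HP,EN}. Our task is to make the shortcuts and the walks discoverable from both ends, at a cost barely larger than the factor by which they shrink the graph.

\paragraph{Outline}
Section \ref{sec:prelim} fixes the model and the parameters. Section \ref{sec:escape} presents and analyzes the Escape Test. Section \ref{sec:msf} uses the test to compute minimum spanning forests, first for integer weights and then with comparisons only. Section \ref{sec:open} lists open questions.

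\section{Preliminaries}\label{sec:prelim}

\paragraph{Machine Model}
We use a RAM with words of $\Theta(\log m)$ bits. The input is read-only and the output is a write-only stream. Random bits must be stored if they are to be read again. Logarithms are in base two, and \defn{with high probability} means with probability at least $1-m^{-10}$. All time and space bounds in our theorems are worst-case.

\paragraph{The Minimum Spanning Forest Problem}
The input is an undirected graph without loops or isolated vertices, given by its concatenated adjacency arrays. Each edge therefore has two entries. From the position of an entry, we assume that we can find in time $O(\log m)$ the endpoints of its edge, the weight, and the position of the other entry. This holds if the arrays have cross pointers, or if each is sorted by neighbor. Until the last part of Section \ref{sec:msf}, weights are integers of $O(\log m)$ bits, which we may shift to be nonnegative. The goal is to print each edge of a minimum spanning forest exactly once, in any order.

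\paragraph{Reducing the Degree}
We work with an auxiliary graph whose vertices are the $N=2m$ entries, numbered $1,\ldots,N$. Entries $i$ and $i+1$ in the same adjacency array are joined by an edge with \defn{key} $i$. The two entries $i<j$ of an input edge of weight $w$ are joined by an edge with key $(w+1)N+i$.

This graph is simple, has maximum degree at most three, and has distinct keys. The edges of the first kind form disjoint paths and have the smallest keys, and contracting them gives back the input. So the unique minimum spanning forest of the auxiliary graph consists of these edges together with a minimum spanning forest of the input. Since a key determines its edge, it suffices to list the keys of this forest.

\paragraph{Parameters}
We assume that $N$ is sufficiently large. Let $L$ be the smallest power of two that is at least $1000\log N$. Our algorithms take an integer parameter $T$ with
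\begin{equation}\label{eq:T}
100\le T\le \frac{\log L}{3\log\log L},
\end{equation}
and we set $k=L^T$. Any constant $T\ge 100$ is allowed once $N$ is large enough. The notation $\poly(k)$ hides an absolute constant exponent, so $\poly(k)=(\log N)^{O(T)}$.

\paragraph{Limited Independence}
A random function is \defn{$q$-wise independent} if its values at any $q$ distinct points are independent and uniform. A random polynomial of degree less than $q$ over $\mathrm{GF}(2^L)$ is such a function on $L$-bit strings \cite{WC}. It can be drawn, stored, and evaluated in time and space $\poly(q,L)$.

Suppose that a deterministic procedure adaptively inspects at most $q$ points of such a function, or of a tuple of independently drawn such functions. Then its output has the same distribution as under full independence. This is because each possible execution is specified by the values at $q$ or fewer points.

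We also use a tail bound of Bellare and Rompel \cite{BR}.
\begin{theorem}\label{thm:BR}
Let $q\ge4$ be even, and let $X$ be a sum of $q$-wise independent random variables with values in $[0,1]$. If $\mu=\E[X]$ and $\lambda>0$, then
\[
\Pr[|X-\mu|\ge\lambda]\le 8\left(\frac{q\mu+q^2}{\lambda^2}\right)^{q/2}.
\]
\end{theorem}

\section{An Escape Test with Running Time $K^{1+\epsilon}$}\label{sec:escape}

A \defn{marked graph} is a simple undirected graph of maximum degree at most three in which some vertices are marked. Vertices are named by positive integers. A \defn{probe} of a vertex returns its neighbors and tells whether it is marked.

In the \defn{escape problem}, we are given a marked graph, a vertex $v$, and a budget $K$. We must answer \textsc{yes} if the component of $v$ contains a marked vertex. We must answer \textsc{no} if the component contains no marked vertex and has at most $K$ vertices. In the remaining case, either answer is allowed.

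\paragraph{Algorithm Outline}
We repeatedly replace the component by a connected graph that is smaller by a factor of $k/L^{O(1)}$. The new graph is never stored. Instead, each of its probes is simulated by $kL^{O(1)}$ probes of the old graph. Since $k=L^T$, these two factors are nearly equal when $T$ is large.

To build the new graph, we sample a set of terminals and join them by walks. If each terminal chose its walks independently, then the terminal at the other end would have no way to discover them. We therefore place many parallel arcs on each edge, and we let each vertex match its incoming arcs to its outgoing arcs at random. The resulting walks can be followed in either direction.

This alone is not enough. On a path with terminals at distance $k$, only about one walk in $k$ reaches the next terminal, and launching $k$ walks from each terminal would cancel the decrease in size. So we first add shortcuts that bring every vertex within $L$ edges of a terminal. After that, $L^{O(1)}$ walks per terminal preserve connectivity.

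We now describe one contraction, which has three phases. Through Proposition \ref{prop:contract}, let $G$ be a fixed connected marked graph with at least $kL$ vertices, whose names are at most $N^3$. We write $|G|$ for its number of vertices, and we set
\[
D=L^3,\qquad W=L^6,\qquad R=L^8,\qquad M=L^{31},\qquad q=kL^{37}.
\]
Each vertex $x$ receives three kinds of random data:
\begin{itemize}
\item A \defn{rank} $r(x)\in\{0,\ldots,T\}$ with $\Pr[r(x)\ge t]=L^{-t}$. This is the number of leading zeros among $T$ random digits in base $L$.
\item A \defn{coin} $u(x)$, uniform in $\{0,\ldots,k-1\}$.
\item For each of $R$ \defn{rounds}, a list of $DM$ uniform \defn{sort words} of $L$ bits each.
\end{itemize}
The ranks, the coins, and each position of each round's list come from separate, independently drawn $q$-wise independent functions of the name of $x$. Together these functions form the \defn{seed}, which has $\poly(k)$ bits.

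\paragraph{A Shortcut Phase}
Let $V_t$ be the set of vertices of rank at least $t$. For $0\le t<T$, let $B_t(x)$ consist of the first $L^{t+2}$ vertices found by breadth-first search from $x$ in $G$, with neighbors examined in order of name.

The \defn{shortcut graph} $H$ is the simple graph obtained from $G$ as follows. For every $t<T$, we join distinct vertices $x,y\in V_t$ whenever both $y\in B_t(x)$ and $x\in B_t(y)$. Define the \defn{price} of $x$ to be $c(x)=L^{r(x)}$, and note that $1\le c(x)\le k$.

Call the ranks \defn{good} if every $B_t(x)$ contains at least one vertex of $V_{t+1}$ and at most $2L^2$ vertices of $V_t$.

\begin{lemma}\label{lem:ranks}
The ranks are good with probability at least $1-2^{-L/2}$. If they are good, then $H$ has maximum degree at most $D$, and the neighbors of $x$ in $H$ can be listed using $6L^4c(x)$ probes of $G$ and $\poly(k)$ further time and space.
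\end{lemma}
\begin{proof}
The set $B_t(x)$ does not depend on the seed and has $L^{t+2}\le q$ elements, so its ranks are independent. It misses $V_{t+1}$ with probability $(1-L^{-t-1})^{L^{t+2}}\le e^{-L}$. By a Chernoff bound, it has more than $2L^2$ vertices of $V_t$ with probability at most $e^{-L^2/3}$. A union bound over the at most $N^3T$ pairs $(x,t)$ proves the first claim.

With good ranks, every degree is at most $3+2L^2T\le D$. To list the neighbors of $x$, we consider each $t\le\min\{r(x),T-1\}$. We compute $B_t(x)$, and then $B_t(y)$ for each $y\in B_t(x)\cap V_t$. This takes at most $\sum_{t\le r(x)}(2L^2+1)L^{t+2}\le 6L^4c(x)$ probes.
\end{proof}

\begin{lemma}\label{lem:hops}
If the ranks are good, then every vertex is within distance $L$ of $V_T$ in $H$.
\end{lemma}
\begin{proof}
Write $\dist$ for distance in $G$, and let $\rho_t(x)=\dist(x,V_t)$. For $t<T$, the set $B_t(x)$ contains a vertex of $V_{t+1}$. Hence $\rho_{t+1}(x)<kL$, and
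\begin{equation}\label{eq:ball}
\dist(x,y)<\rho_{t+1}(x)\quad\Longrightarrow\quad y\in B_t(x).
\end{equation}

For $0\le t<T$, define a \defn{$t$-step} from $x$ to be a move to any $y$ with
\[
\dist(x,y)\le\max\{1,\lfloor\rho_{t+1}(x)/6\rfloor\}.
\]
The right side is at least $\rho_{t+1}(x)/12$. Along a shortest path from $x$ to $V_{t+1}$, the function $\rho_{t+1}$ equals the remaining distance. So a longest possible $t$-step along this path removes at least a twelfth of the remaining distance. It follows that from any vertex we can reach a nearest vertex of $V_{t+1}$ in at most $s=\lceil 12\ln(kL)\rceil$ such steps.

We claim that the ends of a $t$-step are within distance $(2s+25)^t$ in $H$. Consider a $t$-step from $x$ to $y$, and let $d=\dist(x,y)$. If $d\le1$ then the claim holds because $H$ contains $G$. Otherwise $\rho_{t+1}(x)\ge 6d$. If $t=0$, then also $\rho_1(y)\ge5d$, so $x$ and $y$ are adjacent in $H$ by \eqref{eq:ball}.

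Now let $t\ge1$, and fix a shortest path between $x$ and $y$. Move along it from $x$ by longest possible $(t-1)$-steps. Stop on reaching $y$, or on being at a vertex $x'$ with $\rho_t(x')\le d$. Every step that does not reach $y$ has length more than $d/12$, so we take at most $12$ steps. Do the same from $y$ toward $x$. If either walk reaches the other end of the path, then the claim follows by induction.

Otherwise the walks stop at vertices $x'$ and $y'$ on the path. From each, take at most $s$ further $(t-1)$-steps to a nearest vertex of $V_t$, and call these vertices $z$ and $z'$. Both are within distance $2d$ of $x$, so $\rho_{t+1}(z)$ and $\rho_{t+1}(z')$ are at least $4d$. Moreover $\dist(z,z')\le3d$. By \eqref{eq:ball}, $z$ and $z'$ are equal or adjacent in $H$. The distance from $x$ to $y$ in $H$ is thus at most
\[
2(12+s)(2s+25)^{t-1}+1\le(2s+25)^t,
\]
which proves the claim.

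Finally, every vertex reaches $V_T$ in at most $s$ of the $(T-1)$-steps, and so is within distance $(2s+25)^T$ of $V_T$ in $H$. By \eqref{eq:T} we have $s=O(\log^2L)$, and thus $(2s+25)^T\le(\log L)^{3T}\le L$.
\end{proof}

\paragraph{A Trail Phase}
Throughout this phase we fix good ranks, and hence the graph $H$. A vertex $x$ is a \defn{terminal} if it is marked or if $u(x)<c(x)$. Every vertex of $V_T$ is a terminal.

In each round, we replace every edge of $H$ by $M$ arcs in each direction. At each vertex $x$, we number the incoming arcs by neighbor and then by copy, and we do the same for the outgoing arcs. We then sort the outgoing arcs, using the $j$-th sort word of $x$ for the $j$-th arc and breaking ties by number. The \defn{matching at $x$} sends the $j$-th incoming arc to the $j$-th outgoing arc in sorted order.

A \defn{trail} starts with an arc leaving a terminal, and follows the matchings until it first enters a terminal. The matchings define a permutation of the arcs, so every trail ends. For the same reason, each arc entering a terminal is the last arc of exactly one trail, and this trail can be followed backward. Call a trail \defn{long} if its distinct interior vertices have total price at least $kL$.

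\begin{lemma}\label{lem:short}
Fix arbitrary matchings for one round. The probability, over the coins, that the round has a long trail is at most $2^{-L}$.
\end{lemma}
\begin{proof}
Fix an arc and follow the matchings from it, ignoring terminals. List the vertices entered, in order of first appearance. Let $S$ be the shortest prefix of this list with total price at least $kL$. If there is no such prefix, then the arc cannot start a long trail.

Otherwise, the arc starts a long trail only if $S$ contains no terminal. The set $S$ does not depend on the coins and has at most $kL\le q$ elements. So this event has probability at most $\prod_{x\in S}(1-c(x)/k)\le e^{-L}$. There are at most $N^3DM$ arcs, and $N^3DMe^{-L}\le2^{-L}$.
\end{proof}

The next lemma shows that trails cross any given cut of the terminals with noticeable probability. It uses the randomness of only a few vertices, which lets us compare a trail with an ordinary random walk.

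\begin{lemma}\label{lem:cross}
Partition the terminals into nonempty sets $A$ and $A'$, and suppose that no edge of $H$ joins $A$ to $A'$. Then there is a set $I$ of at most $2L$ non-terminals with the following property. Fix the matchings outside $I$ arbitrarily, and choose those in $I$ uniformly and independently. With probability at least $1/(4W)$, some trail through $I$ has one end in $A$ and the other in $A'$.
\end{lemma}
\begin{proof}
Assign each vertex to a nearest terminal in $H$. Since $H$ is connected, some edge has one end assigned to $A$ and the other to $A'$. By Lemma \ref{lem:hops}, a shortest path $Q$ from $A$ to $A'$ in $H$ therefore has $\ell\le2L+1$ edges. Let $I$ be its interior, which is nonempty and contains no terminal. Note that $D\ell^2\le W$.

We build a directed multigraph $\Gamma$ on $I\cup\{a,a'\}$, where $a$ represents all of $A$ and $a'$ represents all of $A'$. Extend each arc leaving a vertex of $I$ forward, through the fixed matchings, until it reaches $I$ or a terminal. Extend each arc entering a vertex of $I$ backward in the same way. Each distinct segment obtained becomes one arc of $\Gamma$. Every $x\in I$ has equal in-degree and out-degree in $\Gamma$, and this degree lies between $M$ and $DM$. Moreover, $\Gamma$ has $M$ arcs in each direction along every edge of $Q$, so it is strongly connected.

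The arcs leaving $a$ correspond to the trails through $I$ that start in $A$. The arcs entering $a$ correspond to those that end in $A$. If their numbers differ, then some trail through $I$ has exactly one end in $A$, and we are done. We may therefore assume that in-degree equals out-degree at $a$, and hence at every vertex of $\Gamma$.

Consider the random walk on $\Gamma$ that follows a uniformly random outgoing arc at each step. For disjoint nonempty vertex sets $X$ and $Y$, let $\phi(z)$ be the probability that the walk from $z$ visits $Y$ before $X$. Thus $\phi=0$ on $X$ and $\phi=1$ on $Y$. We use a standard energy argument (see, e.g., \cite{GL}) to show that
\begin{equation}\label{eq:cap}
F:=\sum_{\text{arcs }(z,z')\text{ with }z\in X}\phi(z')\ \ge\ M/\ell.
\end{equation}
Let $g(z)$ be the sum of $\phi(z)-\phi(z')$ over the arcs $(z,z')$ leaving $z$. Then $g$ vanishes outside $X\cup Y$, and it sums to $-F$ on $X$. Because the degrees are balanced, $g$ sums to zero overall, so it sums to $F$ on $Y$. Using balance again,
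\[
\sum_{\text{arcs }(z,z')}(\phi(z)-\phi(z'))^2=2\sum_z\phi(z)g(z)=2F.
\]
The path $Q$ contains a subpath between $X$ and $Y$. By the Cauchy--Schwarz inequality, the arcs along this subpath contribute at least $2M/\ell$ to the left side. This proves \eqref{eq:cap}.

Apply \eqref{eq:cap} with $X=\{a\}$ and $Y=\{a'\}$. At most $\ell DM$ arcs leave $a$, since all of them enter $I$. So for one of them, say $e$, the walk from the head of $e$ visits $a'$ before $a$ with probability at least $1/(D\ell^2)\ge1/W$.

Next apply \eqref{eq:cap} with $X=\{x\}$ and $Y=\{a,a'\}$, where $x\in I$. The walk from $x$ reaches $\{a,a'\}$ before returning to $x$ with probability at least $1/(D\ell)$. A walk stopped at $\{a,a'\}$ therefore visits $x$ at most $D\ell$ times in expectation, and its expected length is at most $D\ell^2\le W$.

By Markov's inequality, the stopped walk from the head of $e$ takes more than $2W^2$ steps with probability at most $1/(2W)$. It repeats an arc within its first $2W^2$ steps with probability at most $(2W^2)^2/(2M)\le1/(4W)$. Hence, with probability at least $1/(4W)$, it ends at $a'$ without repeating an arc.

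Finally, reveal the matchings in $I$ as the trail beginning with $e$ uses them. At each vertex, the trail leaves by a uniformly random \emph{unused} arc. It therefore follows any given sequence of distinct arcs with at least the probability that the random walk does. So it ends in $A'$ with probability at least $1/(4W)$.
\end{proof}

\begin{lemma}\label{lem:connected}
With probability at least $1-2\cdot2^{-L/2}$ over the coins and sort words, the trails of the $R$ rounds, viewed as undirected edges, connect all of the terminals.
\end{lemma}
\begin{proof}
Call the coins \defn{good} if a round with fully independent sort words would have a long trail with probability at most $2^{-L/2}$. By Lemma \ref{lem:short} and Markov's inequality, the coins are good with probability at least $1-2^{-L/2}$. Fix good coins.

We claim that, for any fixed partition of the terminals into nonempty sets $A$ and $A'$, an actual round has a trail between the two sets with probability at least $1/(8W)$. This is clear if an edge of $H$ joins them. Otherwise, take $I$ from Lemma \ref{lem:cross}, and consider the following procedure, which is used only in the analysis. From each arc leaving a vertex of $I$, follow the matchings in both directions. In each direction, stop on reaching a terminal, returning to the initial arc, or seeing $kL$ distinct non-terminals. Accept if a trail between $A$ and $A'$ has been found.

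The procedure inspects the sort words of at most $2L\cdot DM\cdot 2kL\le q$ vertices. We may therefore compute its acceptance probability under full independence. Some vertex of $I$ has two equal sort words with probability at most $2L(DM)^22^{-L}\le2^{-L/2}$. Conditioned on no such tie, the matchings in $I$ are uniform and independent, so Lemma \ref{lem:cross} applies. The procedure finds every trail through $I$ that is not long. It thus accepts with probability at least $1/(4W)-2\cdot2^{-L/2}\ge1/(8W)$, proving the claim.

We finish with a Bor\r{u}vka-style argument that uses fresh randomness in each round, as in \cite{AGM}. Let $Z_i$ be the number of classes into which the first $i$ rounds connect the terminals. If $Z_i\ge2$, then by the claim, round $i+1$ joins any given class to another with probability at least $1/(8W)$. The number of classes drops by at least half the number of classes so joined. Hence
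\[
\E[Z_{i+1}-1]\le\Big(1-\frac1{16W}\Big)\E[Z_i-1],
\]
and $\Pr[Z_R>1]\le N^3e^{-L^2/16}\le2^{-L/2}$.
\end{proof}

\paragraph{An Assembly Phase}
A \defn{port} of a terminal $x$ is an arc that enters or leaves $x$ in one of the rounds. We number the ports of $x$ by round, direction, and arc number. Each terminal has at least one port, and with good ranks it has at most $2DMR=2L^{42}$.

The \defn{contracted graph} $G'$ has a vertex $(x,i)$ for the $i$-th port of each terminal $x$. This vertex is named $(x-1)L^{43}+i$, and it is marked if $x$ is. We join consecutive ports of each terminal. For each trail, we also join the port at which it starts to the port at which it ends. Parallel edges are merged. Each port is an end of exactly one trail, so $G'$ has maximum degree at most three.

\begin{proposition}\label{prop:contract}
With probability at least $1-2/L$ over the seed, all of the following hold.
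\begin{enumerate}
\item $G'$ is a connected marked graph, and it has a marked vertex if and only if $G$ does.
\item If $G$ has no marked vertex, then $|G'|\le|G|\cdot L^{44}/k$.
\item Using at most $kL^6$ probes of $G$ and $\poly(k)$ further time and space, we can simulate a probe of $G'$, or find a vertex of $G'$ when given a vertex of $G$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:ranks}, \ref{lem:short}, and \ref{lem:connected}, the ranks are good, no round has a long trail, and the trails connect the terminals, except with probability $3\cdot2^{-L/2}+R2^{-L}\le1/L$. These events give the first property, since every marked vertex is a terminal.

If there are no marks, then each vertex is a terminal with probability $\sum_t\Pr[r(x)=t]\cdot L^t/k\le(T+1)/k$. By Markov's inequality, there are at most $L(T+1)|G|/k$ terminals, except with probability $1/L$. Multiplying by $2L^{42}$ gives the second property.

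To probe a port, we follow its trail, forward or backward as appropriate. We list the $H$-neighbors of a vertex the first time that we meet it, and we keep this list until the probe is finished. The interior vertices have total price less than $kL$, and each end has price at most $k$. By Lemma \ref{lem:ranks}, we make at most $6L^4(kL+2k)\le kL^6$ probes. The trail repeats no arc, so it has at most $kLDM$ arcs, and the remaining time and space are $\poly(k)$.

Finally, given a vertex $x$ of $G$, we search $B_{T-1}(x)$ for a vertex $z\in V_T$ and return $(z,1)$.
\end{proof}

Iterating the contraction gives the Escape Test.

\begin{theorem}\label{thm:escape}
Consider a marked graph on $\{1,\ldots,N\}$ that can be probed in time and space $\poly(k)$. For any vertex $v$ and any $1\le K\le N$, the escape problem can be solved in time $K^{1+100/T}\poly(k)$ and space $\poly(k)$, with error probability at most $2^{-L}$.
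\end{theorem}
\begin{proof}
Let $G_0$ be the component of $v$, and let $J\ge0$ be the least integer with $K\le(k/L^{44})^J$. For $j=0,1,\ldots,J$, we hold one vertex of a graph $G_j$ and do the following.
\begin{enumerate}
\item Run breadth-first search in $G_j$ until $kL$ vertices have been found or the search ends.
\item If fewer than $kL$ vertices were found, then answer \textsc{yes} if one of them is marked and \textsc{no} otherwise.
\item Otherwise, if $j=J$, answer \textsc{yes}.
\item Otherwise, draw and store a fresh seed, let $G_{j+1}=G_j'$, and find a vertex of $G_{j+1}$.
\end{enumerate}
Since $k/L^{44}\ge L^{56}$, we have $J\le\log N$, and all names are at most $NL^{43J}\le NL^{43}K\le N^3$. Each $G_j$ is determined before its seed is drawn. Thus Proposition \ref{prop:contract} applies at every level, and all of the contractions succeed with probability at least $1-2J/L\ge0.99$. Suppose that they do.

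If $G_0$ has a marked vertex, then so does every $G_j$, and the answer is \textsc{yes}. If $G_0$ has no marked vertex and $|G_0|\le K$, then no $G_j$ has a marked vertex, and $|G_j|\le K(L^{44}/k)^j$. This bound is at most $1$ when $j=J$. So the algorithm stops in Step 2 and answers \textsc{no}.

Let $\tau_j$ be the time needed to probe $G_j$. Then $\tau_{j+1}\le kL^6\tau_j+\poly(k)$, so the total time is $(kL^6)^J\poly(k)$. By the choice of $J$, this is at most
\[
K^{(T+6)/(T-44)}\poly(k)\le K^{1+100/T}\poly(k).
\]
Each level stores one seed and the state of at most one active probe. The total space is therefore $(J+1)\poly(k)=\poly(k)$.

If a run exceeds these bounds or meets an inconsistency, then we stop it and give an arbitrary answer. We make $L$ independent runs and take the majority. This errs with probability at most $2^L(0.01)^{L/2}\le2^{-L}$.
\end{proof}

\section{A Small-Space Minimum-Spanning-Forest Algorithm}\label{sec:msf}

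In this section, $G$ is the auxiliary graph of Section \ref{secprelim}. We write $G[\theta]$ for the spanning subgraph formed by the edges with key at most $\theta$. A \defn{cluster} is the vertex set of a component of some $G[\theta]$. The clusters are the $N$ singletons and the results of at most $N-1$ merges, so there are fewer than $2N$ of them.

\paragraph{The Elder Rule \cite{EH}}
Suppose that the vertices are totally ordered by age. The \defn{death time} $\delta(v)$ of a vertex $v$ is the least $\theta$ for which the component of $v$ in $G[\theta]$ contains an older vertex. If there is no such $\theta$, then $\delta(v)=\infty$.

\begin{lemma}\label{lem:elder}
The finite death times are the keys of the minimum spanning forest of $G$, and each of these keys occurs exactly once.
\end{lemma}
\begin{proof}
We have $\delta(v)>\theta$ exactly when $v$ is the oldest vertex in its component of $G[\theta]$. Insert the edges in order of key, as in Kruskal's algorithm. An edge inside a component is not in the forest, and it causes no death. An edge joining two components is in the forest, and it causes exactly one death, that of the younger of their two oldest vertices.
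\end{proof}

The death times can be computed separately from one another, so the algorithm never needs to remember which edges it has printed. Random ages make most of these computations cheap.

\paragraph{Formal Algorithm Description}
Let $N'=2^{\lceil\log N\rceil}$, and draw an $L$-wise independent function $p$ from the vertices to $\{0,\ldots,N'-1\}$. We say that $x$ is \defn{older} than $v$ if $(p(x),x)$ is lexicographically smaller than $(p(v),v)$. The \defn{budget} of $v$ is
\[
K(v)=\min\{N,\lceil 8LN'/p(v)\rceil\},
\]
where $K(v)=N$ if $p(v)=0$. The Elder Algorithm first checks that
\begin{equation}\label{eq:budget}
\sum_vK(v)\le NL^2.
\end{equation}
If the check fails, then it draws $p$ again, giving up after $L$ attempts.

Let $\textsc{Dead}(v,\theta)$ denote the Escape Test on $G[\theta]$, run from $v$ with budget $K(v)$ and fresh randomness, where the marked vertices are those older than $v$. For each vertex $v$ in turn, the algorithm uses binary search to find the least $\theta$ for which $\textsc{Dead}(v,\theta)$ answers \textsc{yes}. If such a $\theta$ exists and is the key of an input edge, then the algorithm prints that edge.

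\paragraph{Algorithm Analysis}
We first show that the budgets are both affordable and sufficient.

\begin{proposition}\label{prop:budget}
With probability at least $1-2^{-L/2}$, the algorithm finds a function $p$ satisfying \eqref{eq:budget}, and the oldest vertex $v$ of every cluster $C$ satisfies $|C|\le K(v)$.
\end{proposition}
\begin{proof}
For a single draw,
\[
\E[K(v)]\le1+\frac1{N'}\sum_{i=1}^{N'-1}\Big(\frac{8LN'}{i}+1\Big)\le2+8L(1+\ln N')\le L^2/2.
\]
So each draw satisfies \eqref{eq:budget} with probability at least $1/2$, and all $L$ draws fail with probability at most $2^{-L}$.

Every budget is at least $\min\{N,8L\}$, so it remains to consider a cluster $C$ with $|C|>8L$. The number of vertices $x\in C$ with $p(x)<8LN'/|C|$ has mean $\mu\ge8L$. By Theorem \ref{thm:BR} with $\lambda=\mu$, this number is zero with probability at most $8(1/8+1/64)^{L/2}\le8\cdot2^{-L}$. If it is not zero, then the oldest vertex $v$ of $C$ has $p(v)<8LN'/|C|$, and hence $K(v)\ge|C|$. A union bound over the clusters and the $L$ draws completes the proof.
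\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
For any $T$ satisfying \eqref{eq:T}, the Elder Algorithm runs in time $m^{1+100/T}(\log m)^{O(T)}$ and space $(\log m)^{O(T)}$. With high probability, it outputs a minimum spanning forest of the input.
\end{theorem}

Two settings of $T$ are of particular interest.

\begin{corollary}\label{cor:main}
For integer weights of $O(\log m)$ bits, a minimum spanning forest can be output with high probability
\begin{enumerate}
\item in time $O(m^{1+\epsilon})$ and space $(\log m)^{O(1/\epsilon)}$, for any constant $\epsilon\in(0,1)$; or
\item in time $m^{1+o(1)}$ and space $2^{O((\log\log m)^2)}$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume the conclusion of Proposition \ref{prop:budget}. If $\theta\ge\delta(v)$, then the component of $v$ in $G[\theta]$ contains a marked vertex. If $\theta<\delta(v)$, then $v$ is the oldest vertex of this component, which therefore has no marked vertex and has size at most $K(v)$. By Theorem \ref{thm:escape}, $\textsc{Dead}(v,\theta)$ decides whether $\theta\ge\delta(v)$, except with probability $2^{-L}$.

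Keys have $O(\log N)$ bits, so the algorithm makes $O(\log N)$ tests per vertex. With high probability, all of them are correct. Every binary search then finds $\delta(v)$, and the output is correct by Lemma \ref{lem:elder}.

By \eqref{eq:budget}, the running time is at most
\[
\poly(k)\sum_vK(v)^{1+100/T}\le\poly(k)\,N^{100/T}\sum_vK(v)\le N^{1+100/T}\poly(k).
\]
The algorithm stores only the function $p$, a constant number of counters, and the state of one Escape Test. It thus uses space $\poly(k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For the first part, take $T=\lceil200/\epsilon\rceil$. For the second, take the largest $T$ allowed by \eqref{eq:T}. Then $T\to\infty$ and $\poly(k)=2^{O((\log\log m)^2)}=m^{o(1)}$.
\end{proof}

\paragraph{Allowing for Arbitrary Weights}
Only the binary search requires the weights to be short integers. Suppose now that they can only be compared. We order the edges of $G$ as before: first the edges within adjacency arrays, and then the input edges by weight and position. A threshold $\theta$ is now an edge or $\pm\infty$. Lemma \ref{lem:elder}, Proposition \ref{prop:budget}, and the test $\textsc{Dead}$ are unaffected. What changes is that useful thresholds must be found in the graph.

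\begin{theorem}\label{thm:comparison}
Suppose that weights can be accessed only by comparing them. For any constant $\epsilon\in(0,1)$, a minimum spanning forest can be output with high probability in time $O(m^{4/3+\epsilon})$ and space $(\log m)^{O(1/\epsilon)}$.
\end{theorem}
\begin{proof}
Take $T=\lceil200/\epsilon\rceil$, and assume the conclusion of Proposition \ref{prop:budget}. For now, assume also that the Escape Test never errs. To compute $\delta(v)$, we maintain a threshold $\alpha<\delta(v)$, initially $-\infty$, and we proceed in two stages.

\emph{The Sampling Stage.} We perform this stage only if $K(v)>N^{1/3}$. By \eqref{eq:budget}, there are at most $N^{2/3}L^2$ such vertices $v$. Set $\beta=\infty$, and repeat the following $\sigma=\lceil N^{2/3}\rceil$ times. Choose a random vertex and a random $i\in\{1,2,3\}$. If the vertex has an $i$-th incident edge $e$, and $\alpha<e<\beta$, then run $\textsc{Dead}(v,e)$. Set $\beta=e$ if the answer is \textsc{yes}, and $\alpha=e$ otherwise.

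A sample is tested only if it is a strict new maximum among the samples below $\delta(v)$, or a strict new minimum among the others. The $j$-th sample of either kind has this property with probability at most $1/j$. So the expected number of tests is $O(\log N)$.

At the end, no sampled edge lies strictly between $\alpha$ and $\delta(v)$. Each draw picks any given edge with probability $2/(3N)$. The expected number of edges strictly between $\alpha$ and $\delta(v)$ is therefore at most $\sum_{j\ge1}e^{-2j\sigma/(3N)}=O(N^{1/3})$.

\emph{The Growing Stage.} Let $C$ be the component of $v$ in $G[\alpha]$, and recall that $|C|\le K(v)$. Find the smallest edge $e>\alpha$ incident to $C$. If there is none, then $\delta(v)=\infty$. Otherwise $\delta(v)\ge e$, because $C$ does not change before threshold $e$. If $\textsc{Dead}(v,e)$ answers \textsc{yes}, then $\delta(v)=e$. If not, set $\alpha=e$ and repeat.

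Each iteration but the last uses a new edge strictly between the initial $\alpha$ and $\delta(v)$. All of these edges are incident to the largest cluster in which $v$ is oldest, so there are at most $3K(v)$ of them. Whether or not the Sampling Stage was performed, the expected number of iterations is thus $O(N^{1/3})$.

It remains to find $e$. Let $f(x)$ be the smallest edge greater than $\alpha$ at vertex $x$, or $\infty$ if there is none. We maintain a candidate $e^*$, initially $\infty$, and we let $X=\{x\in C:f(x)<e^*\}$. Since $|C|\le K(v)$, an Escape Test on $G[\alpha]$ decides whether $C$ contains a vertex with any given locally checkable property. In particular, it decides whether $X$ is empty, in which case $e^*$ is the answer.

If $X$ is not empty, then draw a pairwise independent function $g$ with range $\{0,\ldots,4N'-1\}$. Use binary search, with $O(\log N)$ Escape Tests, to find the $x\in X$ that minimizes $(g(x),x)$. Set $e^*=f(x)$ and repeat.

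To analyze this loop, choose an integer $b$ such that $\eta=b/(4N')$ lies between $1/(4|X|)$ and $1/(2|X|)$. Any given $x\in X$ is the only element of $X$ with $g(x)<b$ with probability at least $\eta(1-|X|\eta)\ge\eta/2$. Sum over the $\lceil|X|/2\rceil$ elements with the smallest values of $f$. With probability at least $1/16$ one of them is selected, and then $|X|$ at least halves. So finding $e$ takes $O(\log^2N)$ tests in expectation.

\emph{The Total Cost.} Each vertex $v$ makes $O(N^{1/3}\log^2N)$ tests in expectation, all with budget $K(v)$. We restart the computation of $\delta(v)$ whenever it exceeds twice this bound, and we give up after $L$ attempts. By Markov's inequality, we give up on a given vertex with probability at most $2^{-L}$. The total number of tests is now at most $N^2$ in the worst case, so with high probability none of them errs. By \eqref{eq:budget}, the tests take total time $N^{4/3+100/T}\poly(k)$. Drawing the samples takes time $N^{4/3}\poly(k)$, and the space is $\poly(k)$.
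\end{proof}

\section{Conclusion and Open Questions}\label{sec:open}

We have shown that polylogarithmic memory suffices to compute an exact minimum spanning forest in time $O(m^{1+\epsilon})$. The elder rule divides the problem into separate searches whose budgets sum to $\tilde O(m)$, and the Escape Test performs each search in time close to its budget. The result is asymptotic. We have not tried to optimize the exponents of the logarithms, and they are far too large for the algorithm to be practical.

Several questions remain. The most immediate is whether the exponent $4/3$ in Theorem \ref{thm:comparison} can be lowered to $1$, or whether comparisons are really weaker than integer weights in small space. We also do not know whether the forest can be computed equally quickly by a deterministic algorithm, or in $O(\log m)$ bits.

Finally, our contraction preserves connectivity, but it does not preserve quantities such as effective resistances or the sizes of cuts. A version that approximately preserved them, at a similar cost per probe, could lead to fast small-space algorithms for Laplacian systems and minimum cuts.

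\end{document}
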